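\documentclass[a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\OK}{\mathcal{O}_K}
\newcommand{\UK}{\mathcal{U}_K}
\newcommand{\Nm}{\mathcal{N}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\PP}{\mathrm{P}}

\title[Exponential rank of universal forms]{Exponential lower bounds for the ranks of universal quadratic forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider classical universal quadratic forms over a totally real field $K$ of large degree $d$. We prove that if $K$ has units of all signatures and class number at most $A^d$, then every such form has at least $c^d$ variables, where $c=c(A)>1$. Without the assumption on units, the same bound holds for definite forms of at least one signature. For fields of bounded root discriminant, this exponential growth is the true order of magnitude. The proof uses the recently announced zero-free half-plane for Hecke $L$-functions, which is not needed if $K$ has bounded root discriminant and many primes of small norm.

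Our main tool is valid over every totally real field: in a lattice of rank $r$, the vectors whose values have bounded root norm lie in $r^{O(1)}$ subspaces of bounded dimension.
\end{abstract}

\maketitle

\section{Introduction}

By Lagrange's theorem, four variables are enough for a positive definite quadratic form to represent all positive integers. Let $K$ be a totally real field. A totally positive definite form over its ring of integers $\OK$ is \emph{universal} if it represents every totally positive element of $\OK$. Such forms always exist, by Hsia, Kitaoka and Kneser \cite{HKK}, and the basic problem is to find out how many variables they need. We write $m(K)$ for the least rank of a universal \emph{classical} lattice over $\OK$, i.e., of one with integral bilinear form. Lattices need not be free, so a lower bound for $m(K)$ applies in particular to classical forms.

Maass \cite{Ma} found that three squares suffice over $\Q(\sqrt5)$, and Kitaoka conjectured that three variables suffice over only finitely many fields. The quadratic fields with this property were determined by Chan, Kim and Raghavan \cite{CKR}. Kr\'asensk\'y, Tinkov\'a and Zemkov\'a \cite{KTZ} excluded all biquadratic fields and asked what happens in four and more variables. Kala and Yatsyna \cite{KY} proved finiteness in each degree, and Kala, Kominers, Oller and Yatsyna \cite{KKOY} have now settled the conjecture: a classical universal form has at least four variables unless $K$ is $\Q(\sqrt2)$, $\Q(\sqrt3)$ or $\Q(\sqrt5)$.

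One expects the truth to be much larger than four when the degree is large. Two sources of large rank are known. The first is the presence of many totally positive units that are different modulo squares, which gives nothing if $K$ has units of all signatures. The second is a discriminant that is large compared with the degree, as in the works of Blomer and Kala \cite{BK}, Kala \cite{Ka}, Man \cite{Man}, Oller \cite{Ol} and Yatsyna \cite{Ya}. Neither applies to a field with units of all signatures and small discriminant, and we are not aware of a published bound larger than four for such fields in general. We prove an exponential one.

\begin{theorem}\label{Thm:Main}
For every $A\geq2$ there are $c>1$ and $d_0$ with the following property. Let $K$ be a totally real field of degree $d\geq d_0$ with units of all signatures and with class number at most $A^d$. Then every classical universal quadratic lattice over $\OK$ has rank at least $c^d$.
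\end{theorem}

The condition on units can be dropped if all signatures are treated alike. For $s\in\{\pm1\}^d$, consider the classical lattices that are definite of sign $s_i$ at the $i$-th real place and represent all integers of signature $s$. Let $m_s(K)$ be their least rank, and put
\[
m^*(K)=\max_s m_s(K).
\]
Scaling by units shows that $m^*(K)=m(K)$ if $K$ has units of all signatures. Thus Theorem~\ref{Thm:Main} is a special case of the next result.

\begin{theorem}\label{Thm:General}
For every $A\geq2$ there are $c>1$ and $d_0$ such that $m^*(K)\geq c^d$ for every totally real field $K$ of degree $d\geq d_0$ and class number at most $A^d$.
\end{theorem}

The proof occupies Subsection~\ref{Subsec:Moderate} and Section~\ref{Sec:Special}. The hypothesis holds for all fields of bounded root discriminant $\Delta^{1/d}$, where $\Delta$ is the discriminant of $K$; see \eqref{Eq:ClassNumber}. Such fields exist in arbitrarily large degree, for instance in infinite class field towers. In Appendix~\ref{App} we show that $m^*(K)\leq 10^{6d}\Delta^4$ for every $K$, and so we obtain the exact order of growth for them.

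\begin{corollary}\label{Cor:Order}
For every $A\geq2$ there are $c,C>1$ such that $c^d\leq m^*(K)\leq C^d$ for all totally real fields of sufficiently large degree $d$ with $\Delta\leq A^d$.
\end{corollary}

These results use one deep analytic input, a zero-free half-plane for Hecke $L$-functions (Theorem~\ref{Thm:HalfPlane}). We quote it from a recent preprint of Liu \cite{Li}. It is a weak form of the generalized Riemann hypothesis, and a cautious reader may regard it as a hypothesis of Theorems~\ref{Thm:Main} and~\ref{Thm:General} and Corollary~\ref{Cor:Order}. It serves only to supply prime ideals. The next two theorems do not depend on it.

\begin{theorem}\label{Thm:Split}
For every $A\geq2$ there are $c>1$ and $d_0$ such that $m^*(K)\geq c^d$ for every totally real field $K$ of degree $d\geq d_0$ with $\Delta\leq A^d$ that has at least $d/A$ prime ideals of norm at most~$A$.
\end{theorem}

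This applies, for example, to every totally real unramified tower in which some prime splits completely. It is proved in Subsection~\ref{Subsec:Split}.

All the lower bounds come from a structure theorem for short vectors, in which the constants depend neither on the field nor on its degree. We write $\Nm$ for the norm.

\begin{theorem}\label{Thm:Cover}
For every $x\geq1$ there are positive integers $D$ and $n$ with the following property. Let $K$ be any totally real field, $d$ its degree, and $(L,Q)$ a classical definite lattice of rank $r$ over $\OK$. Then the vectors $v\in L$ with $|\Nm(Q(v))|\leq x^d$ are contained in a union of at most $(r+1)^D$ subspaces of $L\otimes K$, each of dimension at most $n$ over $K$.
\end{theorem}

The proof is in Subsections~\ref{Subsec:Minors} and~\ref{Subsec:Cover}. Two special cases are familiar. For $x<\sqrt2$, any two such vectors are proportional or orthogonal, so they lie on at most $r$ lines. For $K=\Q$, Regev and Stephens-Davidowitz \cite{RS} bound even the number of such vectors by $r^{O(x)}$. Applying their theorem to a trace form over $K$ gives an exponent proportional to $d$, which is too weak for our purpose.

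\medskip

Section~\ref{Sec:Prelim} fixes the notation and collects what we need about prime ideals, and Section~\ref{Sec:Idea} explains the strategy. In Section~\ref{Sec:Prep} we prove Theorem~\ref{Thm:Cover} and deduce a descent lemma from it. The descent is carried out in Section~\ref{Sec:Main}. Fields of very large discriminant need a different argument, given in Section~\ref{Sec:Special}. We end with the cases that remain open.

\section{Preliminaries}\label{Sec:Prelim}

\subsection{Algebraic integers}
Throughout, $K$ is a totally real field of degree $d$ with embeddings $\sigma_1,\dots,\sigma_d$, discriminant $\Delta$, class number $h$ and narrow class number $h^+\leq2^dh$. The \emph{signature} of $\alpha\in K^\times$ is the vector of signs of the numbers $\sigma_i(\alpha)$. The \emph{size} of $\alpha\in K$ is its root norm
\[
\nu(\alpha)=|\Nm(\alpha)|^{1/d}.
\]
Size is multiplicative, and nonzero algebraic integers have size at least $1$. We often use H\"older's inequality in the form
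\begin{equation}\label{Eq:Holder}
\prod_{i=1}^d\Bigl(\sum_t a_{i,t}\Bigr)^{1/d}\geq\sum_t\prod_{i=1}^d a_{i,t}^{1/d}\qquad(a_{i,t}\geq0).
\end{equation}

Let $\UK$, $\UK^+$ and $\UK^2$ be the groups of units, of totally positive units and of squares of units. Since $|\UK/\UK^2|=2^d$, the signatures of units form a subgroup of index $|\UK^+/\UK^2|$ in $\{\pm1\}^d$.

The number of nonzero ideals of norm at most $Y$ is at most $\zeta_K(2)Y^2\leq\zeta(2)^dY^2\leq2^dY^2$. Each ideal class contains an ideal of norm at most $\sqrt\Delta$, so
\begin{equation}\label{Eq:ClassNumber}
h\leq2^d\Delta.
\end{equation}

\subsection{Quadratic lattices}
By a \emph{lattice} we mean a finitely generated torsion-free $\OK$-module $L$ with a symmetric bilinear form $B\colon L\times L\to\OK$, which is \emph{definite} of some signature $s$. That is, $s_i\sigma_i(B)$ is positive definite on $L\otimes_{\sigma_i}\R$ for each $i$. In particular, all our lattices are classical. We put $Q(v)=B(v,v)$ and write $|v|_i=|\sigma_i(Q(v))|^{1/2}$ for the Euclidean length at the $i$-th place. The lattice is \emph{universal} if $Q(L)$ contains all elements of $\OK$ of signature $s$. Universal lattices of every signature exist by Proposition~\ref{Prop:Upper}.

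\begin{lemma}\label{Lemma:Gain}
If $v,w\in L$ are linearly independent, then $\nu(B(v,w))^2\leq\nu(Q(v))\,\nu(Q(w))-1$.
\end{lemma}

\begin{proof}
The integer $\gamma=Q(v)Q(w)-B(v,w)^2$ is totally positive, so $\nu(\gamma)\geq1$. Apply \eqref{Eq:Holder} to $Q(v)Q(w)=B(v,w)^2+\gamma$.
\end{proof}

\begin{lemma}\label{Lemma:Family}
Let $r=m^*(K)$. There is a family of at most $r$ lattices, each of rank at most $r$, such that every nonzero element of $\OK$ has an associate represented by one of them.
\end{lemma}

\begin{proof}
Choose one signature in each coset of the group of signatures of units, and take a universal lattice of least rank for it. It remains to recall why $|\UK^+/\UK^2|\leq m(K)$. Vectors that represent different classes of $\UK^+/\UK^2$ are not proportional, so they are orthogonal by Lemma~\ref{Lemma:Gain}.
\end{proof}

\subsection{Prime ideals of small norm}

\begin{theorem}[{\cite[Theorem 17.1]{Li}}]\label{Thm:HalfPlane}
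Let $\psi$ be a Hecke character of finite order over any number field. Then $L(z,\psi)$ has no zeros with $\operatorname{Re}z>31/32$.
\end{theorem}

Liu states a larger half-plane. The result follows the proof of the quasi-Riemann hypothesis in \cite{OAI}. Banks \cite[Introduction]{Ba} reports a second, formalized proof with the constant $31/32$. Any absolute constant below $1$ would do for us. We need only the following standard consequence.

\begin{lemma}\label{Lemma:Primes}
There is an absolute constant $C_0$ such that the following holds whenever $d\geq2$.
\begin{enumerate}
\item If $X\geq(2\log\Delta)^{C_0}$, then $K$ has at least $X^{1/2}$ prime ideals of norm at most $X$.
\item If $X\geq(2h^+\log\Delta)^{C_0}$ and $\mathcal C$ is a narrow ideal class, then there are at least $X^{1/2}$ rational primes $p\leq X$ such that $p\nmid\Delta$ and $\mathcal C$ contains a prime ideal of norm $p$.
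\end{enumerate}
\end{lemma}

\begin{proof}
All implied constants are absolute, and $d\ll\log\Delta$ by Minkowski's bound. Fix a nonzero smooth function $\varphi\colon\R\to[0,1]$ supported in $[\frac12,1]$, with Mellin transform $\tilde\varphi$. For a narrow class character $\psi$ and $X\geq4$, the explicit formula reads
\[
\sum_{\mathfrak a}\Lambda(\mathfrak a)\psi(\mathfrak a)\varphi(\Nm\mathfrak a/X)
=\mathbf 1_{\psi=1}\,\tilde\varphi(1)X-\sum_\rho\tilde\varphi(\rho)X^\rho+O(d).
\]
Here $\rho$ runs over the nontrivial zeros, and $O(d)$ accounts for the trivial ones. There are $O(\log\Delta+d\log(|t|+2))$ nontrivial zeros with $|\operatorname{Im}\rho-t|\leq1$; see \cite[Proposition 5.7 and Theorem 5.11]{IK} for these facts. As $\tilde\varphi$ decays rapidly in vertical strips, Theorem~\ref{Thm:HalfPlane} bounds the sum over $\rho$ by $O(X^{31/32}\log\Delta)$.

For (1), take $\psi=1$ and put $H=1$. For (2), isolate $\mathcal C$ by orthogonality of characters and put $H=h^+$. The ideals whose norm is not prime contribute $O(d\sqrt X\log X)$. Those of a given prime norm contribute at most $d\log X$, and $O(\log\Delta)$ primes divide $\Delta$. So the number of suitable $p$ is at least
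\[
\frac1{d\log X}\Bigl(\frac{\tilde\varphi(1)X}{H}-O\bigl(X^{31/32}\log^2\Delta\bigr)\Bigr).
\]
Since $2H\log\Delta\leq X^{1/C_0}$, this exceeds $X^{1/2}$ if $C_0$ is large.
\end{proof}

For the rest of the paper we put
\[
X_1=\max\bigl\{4^d,\ (2h^+\log\Delta)^{C_0}\bigr\}.
\]

\section{Idea of the proof}\label{Sec:Idea}

By Lemma~\ref{Lemma:Gain}, elements of size less than $\sqrt2$ in different square classes are represented by orthogonal vectors. If $h^+$ is subexponential in $d$ and $\Delta$ is not enormous, then Lemma~\ref{Lemma:Primes} provides exponentially many such elements, and we are done at once. The difficulty is that for a class number as large as $A^d$, we know how to find elements only of some large bounded size $x_0$. At that size nothing forces orthogonality.

We use the universal lattice itself to produce smaller elements. If $v$ and $w$ are independent and represent elements of size at most $x$, then $B(v,w)$ has size at most $\sqrt{x^2-1}$. After multiplication by a unit, it is represented again, and we can repeat the step. For lattices of rank one, taking $B(v,w)$ amounts to extracting a square root, and arguments of that kind go back to Siegel \cite{Si}; see also \cite{KKOY}.

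The danger is that $B(v,w)$ is zero, or always the same up to units. To prevent this, we prescribe the valuations of $Q(v)$ at some primes of small norm, and choose $w\equiv v$ modulo a suitable ideal $\m$. Then $B(v,w)\equiv Q(v)\pmod\m$, so the smaller element inherits these valuations.

To find such a pair in a lattice of rank $r$, the pigeonhole principle asks for $(\Nm\m)^r$ vectors, which is hopeless when $r$ is nearly exponential in $d$. Theorem~\ref{Thm:Cover} reduces this number to $(r\Nm\m)^{O(1)}$. A bounded number of steps then costs only a power of $rd$. Unless this power exceeds $2^d$, the descent ends with a nonzero integer of size less than $1$.

This argument needs primes of small norm, and Lemma~\ref{Lemma:Primes} gives them only if $\log\Delta$ is not too large. We therefore distinguish two cases in Theorem~\ref{Thm:General}:
\begin{enumerate}
\item[(I)] $\Delta\leq d^dX_1^{4d}$, where we use the descent;
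\item[(II)] $\Delta>d^dX_1^{4d}$, where prime elements give orthogonal vectors directly.
\end{enumerate}

\section{Preparation for the proof}\label{Sec:Prep}

In the first two subsections we fix $x\geq1$ and a lattice $L$ of rank $r$. We call $v\in L$ \emph{short} if $v\neq0$ and $\nu(Q(v))\leq x$. Let $k$ be the least integer with
\begin{equation}\label{Eq:k}
1+\frac12+\dots+\frac1k>ex^2,
\end{equation}
where $e$ is the base of the natural logarithm.

\subsection{Minors}\label{Subsec:Minors}
We first show that a matrix of inner products of short vectors cannot be in general position.

\begin{lemma}\label{Lemma:Carleman}
Let $v_1,\dots,v_k$ be short. Then there is $j\in\{1,\dots,k\}$ such that, for all short $w_1,\dots,w_j$, some $j\times j$ minor of the $k\times j$ matrix $\bigl(B(v_a,w_b)\bigr)$ is zero.
\end{lemma}

\begin{proof}
At the $i$-th place, write $\langle\cdot,\cdot\rangle_i$ for the Euclidean inner product and $\hat v=v/|v|_i$. The operator
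\[
S_i\colon u\longmapsto\sum_{a=1}^k\langle u,\hat v_a\rangle_i\,\hat v_a
\]
is positive semidefinite of trace $k$. Let $\lambda_{i,1}\geq\lambda_{i,2}\geq\cdots$ be its eigenvalues, extended by zeros.

Suppose that the lemma fails. Fix $j\leq k$ and choose short $w_1,\dots,w_j$ for which all the minors are nonzero. Consider the $k\times j$ matrix $G_i=\bigl(\langle\hat v_a,\hat w_b\rangle_i\bigr)$, and let $G_{i,I}$ be its submatrix with rows in $I$. The vector $\omega=\hat w_1\wedge\dots\wedge\hat w_j$ has length at most $1$, so the Cauchy--Binet formula gives
\[
\sum_{|I|=j}(\det G_{i,I})^2=\det(G_i^{\mathrm T}G_i)=\bigl\langle\omega,(\wedge^jS_i)\omega\bigr\rangle_i\leq\lambda_{i,1}\cdots\lambda_{i,j}.
\]
Each minor of $\bigl(B(v_a,w_b)\bigr)$ is a nonzero algebraic integer. Hence for every $I$,
\[
\prod_{i=1}^d|\det G_{i,I}|^{2/d}\geq\prod_{a\in I}\nu(Q(v_a))^{-1}\prod_{b=1}^j\nu(Q(w_b))^{-1}\geq x^{-2j}.
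\]
By \eqref{Eq:Holder}, it follows that
\[
\prod_{i=1}^d(\lambda_{i,1}\cdots\lambda_{i,j})^{1/d}\geq\binom kjx^{-2j}\geq\Bigl(\frac{k}{jx^2}\Bigr)^j.
\]
Taking $j$-th roots and using the inequality of arithmetic and geometric means, we get
\[
\frac1d\sum_{i=1}^d(\lambda_{i,1}\cdots\lambda_{i,j})^{1/j}\geq\frac{k}{jx^2}.
\]
Now sum over $j=1,\dots,k$. Carleman's inequality $\sum_j(a_1\cdots a_j)^{1/j}\leq e\sum_ja_j$, valid for $a_j\geq0$, bounds the sum of the left-hand sides by $ek$. This contradicts \eqref{Eq:k}.
\end{proof}

For a finite set $W\subseteq L$, the \emph{$W$-row} of a vector $v$ is $\bigl(B(v,w)\bigr)_{w\in W}\in K^W$. The point of the next lemma is that $k$ does not depend on the cardinality of $W$.

\begin{lemma}\label{Lemma:Ramsey}
For every $t\geq0$ there is a positive integer $R(t)$, depending only on $x$ and $t$, with the following property. Let $W$ be a set of at most $t$ short vectors. Then any $R(t)$ short vectors contain a subset of at most $k$ vectors whose $W$-rows are linearly dependent.
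\end{lemma}

\begin{proof}
Consider a set of short vectors with no such subset. For each $j\leq k$ and each of its $j$-element subsets $I$, we can choose a $j$-element subset $\chi(I)\subseteq W$ such that the minor with rows $I$ and columns $\chi(I)$ is nonzero. This colours the $j$-element subsets with at most $2^t$ colours.

Apply Ramsey's theorem successively for $j=1,\dots,k$. If our set is large enough in terms of $k$ and $t$, we find $v_1,\dots,v_k$ in it such that, for each $j$, all $j$-element subsets of $\{v_1,\dots,v_k\}$ have the same colour. This contradicts Lemma~\ref{Lemma:Carleman}.
\end{proof}

\subsection{Covering the short vectors}\label{Subsec:Cover}
Put $y=k^2x^{2k-1}$. Let $W$ be a finite set of short vectors. We call a nonzero vector $z\in L$ \emph{$W$-admissible} if
\begin{itemize}
\item $z$ is orthogonal to $W$,
\item $\nu(Q(z))\leq y$, and
\item $z$ lies in the $K$-span of at most $k$ short vectors.
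\end{itemize}
Let $Z(W)$ be the $K$-span of the $W$-admissible vectors. Let $V(W)$ be the $K$-span of the short vectors orthogonal to $Z(W)$.

\begin{lemma}\label{Lemma:Dimension}
If $|W|\leq t$, then $\dim V(W)<R(t)$.
\end{lemma}

\begin{proof}
Otherwise $V(W)$ contains $R(t)$ linearly independent short vectors. Choose a minimal subset $v_1,\dots,v_j$ of them with dependent $W$-rows; by Lemma~\ref{Lemma:Ramsey}, we can take $j\leq k$. The matrix of these rows has rank $j-1$. Pick $w_1,\dots,w_{j-1}\in W$ whose columns are independent, and let $\mu_a\in\OK$ be the minor on these columns that omits the $a$-th row (with $\mu_1=1$ if $j=1$). Put
\[
z=\sum_{a=1}^j(-1)^a\mu_av_a\in L\cap V(W).
\]
Some $\mu_a$ is nonzero, so $z\neq0$. For $w\in W$, the number $B(z,w)$ is, up to sign, a $j\times j$ determinant formed from columns of a matrix of rank $j-1$. Thus $z$ is orthogonal to $W$.

At each place, $\mu_a$ is up to sign the inner product of $\bigwedge_{a'\neq a}v_{a'}$ and $\bigwedge_bw_b$. Therefore
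\[
|z|_i\leq j\prod_{a=1}^j|v_a|_i\prod_{b=1}^{j-1}|w_b|_i
\]
for all $i$, and so $\nu(Q(z))\leq j^2x^{2j-1}\leq y$. Hence $z$ is $W$-admissible. It lies in both of the mutually orthogonal spaces $Z(W)$ and $V(W)$, so $Q(z)=0$. This is impossible in a definite lattice.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm:Cover}]
We build a rooted tree whose vertices are labelled by finite sets of short vectors. The root has the label $\emptyset$. At a vertex with label $W$, choose a basis of $Z(W)$ consisting of $W$-admissible vectors. For each basis vector $z$, choose a set $W_z$ of at most $k$ short vectors whose span contains $z$, and create a child with label $W\cup W_z$. Each vertex has at most $r$ children.

Given a short vector $v$, we walk down from the root. At a vertex with label $W$, we stop if $v$ is orthogonal to $Z(W)$; then $v\in V(W)$. Otherwise $B(v,z)\neq0$ for one of the chosen basis vectors $z$, and we pass to the corresponding child.

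Let $z_1,\dots,z_\ell$ be the basis vectors used in the first $\ell$ steps. Each $z_t$ is orthogonal to $W_{z_1}\cup\dots\cup W_{z_{t-1}}$, so these vectors are pairwise orthogonal. Bessel's inequality gives
\[
|\sigma_i(Q(v))|\geq\sum_{t=1}^\ell\frac{\sigma_i(B(v,z_t))^2}{|\sigma_i(Q(z_t))|}\qquad(i=1,\dots,d).
\]
The numbers $B(v,z_t)$ are nonzero algebraic integers, so \eqref{Eq:Holder} yields $x\geq\ell/y$.

Thus the walk stops after at most $D=\lfloor xy\rfloor$ steps. There are at most $1+r+\dots+r^D\leq(r+1)^D$ vertices of depth at most $D$, and their labels $W$ have at most $kD$ elements. The corresponding spaces $V(W)$ contain all short vectors, and by Lemma~\ref{Lemma:Dimension} their dimensions are at most $n=R(kD)$.
\end{proof}

\subsection{Patterns of valuations}
A \emph{pattern} is a pair $(T,E)$, where $T$ is a nonempty finite set of prime ideals and $E\subseteq T$. Its \emph{weight} is $\Nm(T)=\prod_{\p\in T}\Nm\p$; note that $|T|\leq\log_2\Nm(T)$. An element of $\OK$ \emph{realizes} the pattern if it has valuation $1$ at every prime in $E$ and valuation $0$ at every prime in $T\setminus E$. Such an element is nonzero. Whether an element realizes the pattern depends only on its class modulo
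\[
\m_T=\prod_{\p\in T}\p^2.
\]
The \emph{odd part} of a nonzero $\alpha\in\OK$ is the set of primes at which $\alpha$ has odd valuation. It has at most $d\log_2\nu(\alpha)$ elements.

\begin{lemma}\label{Lemma:Descent}
Let $1\leq x\leq x_0$, let $D$ and $n$ be the constants of Theorem~\ref{Thm:Cover} for $x_0$, and let $M\geq m^*(K)+1$. Suppose that a pattern of weight at most $M$ is realized by more than $M^{D+2n+1}$ elements of size at most $x$ with pairwise different odd parts. Then it is realized by an element of size at most $\sqrt{x^2-1}$.
\end{lemma}

\begin{proof}
Let $(T,E)$ be the pattern and $r=m^*(K)$. Multiplication by a unit changes neither size nor valuations. So we may assume that each of the given elements is represented by a vector in one of the lattices of Lemma~\ref{Lemma:Family}. By Theorem~\ref{Thm:Cover}, these vectors lie in at most $r(r+1)^D\leq M^{D+1}$ sublattices of rank at most $n$. For each such sublattice $N$, we have $|N/\m_TN|\leq(\Nm\m_T)^n\leq M^{2n}$.

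Hence two of the vectors, say $v$ and $w$, lie in the same $N$ and satisfy $w-v\in\m_TN$. Then
\[
B(v,w)=Q(v)+B(v,w-v)\equiv Q(v)\pmod{\m_T},
\]
so $B(v,w)$ realizes the pattern. The vectors $v$ and $w$ are not proportional, because $Q(v)$ and $Q(w)$ have different odd parts. Lemma~\ref{Lemma:Gain} now gives $\nu(B(v,w))^2\leq x^2-1$.
\end{proof}

\section{Proof in the main cases}\label{Sec:Main}

In this section $d\geq2$ and $r=m^*(K)$, and all constants depend only on $A$. We denote by $\PP(x,M)$ the statement
\begin{center}
\emph{every pattern of weight at most $M$ is realized by an element of size at most $x$.}
\end{center}
Note that $\PP(0,M)$ is false as soon as $K$ has a prime ideal of norm at most $M$.

\subsection{Case (I) of Theorem~\ref{Thm:General}}\label{Subsec:Moderate}
Assume that $h\leq A^d$ and $\Delta\leq d^dX_1^{4d}$. Since $\log X_1\ll d+\log\log\Delta$, we have $\log\Delta\ll d^2+d\sqrt{\log\Delta}$. Therefore
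\begin{equation}\label{Eq:Moderate}
\log\Delta\ll d^2\qquad\text{and}\qquad\log X_1\ll d.
\end{equation}
Fix an integer $x_0=x_0(A)$ such that $2^dX_1\leq x_0^d$. Let $D$ and $n$ be the constants of Theorem~\ref{Thm:Cover} for~$x_0$.

\begin{lemma}\label{Lemma:Start}
The statement $\PP(x_0,2^d)$ holds.
\end{lemma}

\begin{proof}
Let $(T,E)$ have weight at most $2^d$, so that $|T|\leq d$. Put $\mathfrak a=\prod_{\p\in E}\p$. By Lemma~\ref{Lemma:Primes}(2), the narrow class of $\mathfrak a^{-1}$ contains at least $X_1^{1/2}\geq2^d>d$ prime ideals of norm at most $X_1$. One of them, say $\mathfrak q$, is not in $T$. A generator of $\mathfrak{aq}$ realizes the pattern and has size at most $(2^dX_1)^{1/d}\leq x_0$.
\end{proof}

Put $Y=(r+1)d$.

\begin{lemma}\label{Lemma:Step}
There is $\kappa=\kappa(A)>1$ such that, for all $M\geq Y$ and $1\leq x\leq x_0$,
\[
\PP(x,M^\kappa)\ \Longrightarrow\ \PP\bigl(\sqrt{x^2-1},M\bigr).
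\]
Moreover, $K$ has a prime ideal of norm at most $Y^\kappa$.
\end{lemma}

\begin{proof}
Put $X=M^{\kappa-1}$. By \eqref{Eq:Moderate} and $M\geq2d$, we can choose $\kappa$ so large that, for all $M\geq Y$,
\[
X\geq(2\log\Delta)^{C_0}\qquad\text{and}\qquad\frac{X^{1/2}-\log_2M}{d\log_2x_0}>M^{D+2n+1}.
\]
Lemma~\ref{Lemma:Primes}(1) then gives at least $X^{1/2}$ prime ideals of norm at most $X$. For $M=Y$, this proves the last assertion.

Assume $\PP(x,M^\kappa)$, and let $(T,E)$ have weight at most $M$. At least $X^{1/2}-\log_2M$ primes $\p$ of norm at most $X$ lie outside $T$. For each of them, the pattern $(T\cup\{\p\},E\cup\{\p\})$ has weight at most $M^\kappa$, so it is realized by some $\alpha_\p$ of size at most $x$.

The odd part of $\alpha_\p$ contains $\p$ and has at most $d\log_2x_0$ elements. So each odd part occurs for at most $d\log_2x_0$ primes $\p$, and the elements $\alpha_\p$ have more than $M^{D+2n+1}$ different odd parts. They all realize $(T,E)$, and Lemma~\ref{Lemma:Descent} applies.
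\end{proof}

Let $J=x_0^2$, and suppose that $Y^{\kappa^{J+1}}\leq2^d$. Starting from Lemma~\ref{Lemma:Start} and applying Lemma~\ref{Lemma:Step} repeatedly, we obtain
\[
\PP\bigl(\sqrt{J-j},\,Y^{\kappa^{J+1-j}}\bigr)\qquad\text{for }j=0,1,\dots,J.
\]
The last of these statements is $\PP(0,Y^\kappa)$, which is false. Therefore
\[
(r+1)d>2^{d/\kappa^{J+1}}.
\]
As $\kappa$ and $J$ depend only on $A$, this proves Theorem~\ref{Thm:General} in case (I).

\subsection{Fields with many primes of small norm}\label{Subsec:Split}
We now prove Theorem~\ref{Thm:Split}, without using Lemma~\ref{Lemma:Primes}. Assume that $\Delta\leq A^d$ and that $K$ has at least $d/A$ prime ideals of norm at most $A$. Put $x_0=\lceil4\sqrt A\,\rceil$, and let $D$ and $n$ be the constants of Theorem~\ref{Thm:Cover} for $x_0$.

To start the descent, we use Chebotarev's theorem on products of linear forms \cite[Theorem 457]{HW}. It says that on any translate of a full $\Z$-lattice of covolume $V$ in $\R^d$, the infimum of $|y_1\cdots y_d|$ is at most $2^{-d/2}V$. Let $(T,E)$ have weight at most $2^d$. By the Chinese remainder theorem, it is realized by all elements of some coset of $\m_T$. The ideal $\m_T$ has covolume $\Nm(T)^2\sqrt\Delta\leq x_0^d$, so this coset contains an element of size at most $x_0$. Thus $\PP(x_0,2^d)$ holds.

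Put $Y=\max\{r+1,A\}$ and $\kappa=1+(D+2n+2)\log_2A$. We claim that
\[
\PP(x,M^\kappa)\ \Longrightarrow\ \PP\bigl(\sqrt{x^2-1},M\bigr)
\]
whenever $1\leq x\leq x_0$, $M\geq Y$ and $M^\kappa\leq2^{d/A}$.

Indeed, let $(T,E)$ have weight at most $M$, and let $t$ be the least integer with $2^t>M^{D+2n+1}$. Then $2^t\leq M^{D+2n+2}$, and so
\[
2^{|T|+t}\leq MA^t\leq M^\kappa\leq2^{d/A}.
\]
Hence there is a set $T'$ of $t$ primes of norm at most $A$ that is disjoint from $T$. The $2^t$ patterns $(T\cup T',E\cup E')$ with $E'\subseteq T'$ have weight at most $M^\kappa$, so they are realized by elements of size at most $x$. These elements realize $(T,E)$ and have pairwise different odd parts. The claim follows from Lemma~\ref{Lemma:Descent}.

Let $J=x_0^2$. If $Y^{\kappa^J}\leq2^{d/A}$, then $J$ applications of the claim give $\PP(0,Y)$. This is false, as there is a prime of norm at most $A\leq Y$. Therefore $\max\{r+1,A\}>2^{d/(A\kappa^J)}$, which proves Theorem~\ref{Thm:Split}.

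\section{Proof in the special case of very large discriminant}\label{Sec:Special}

It remains to treat case (II). We use the principle that a field of large discriminant has no small generator, which was applied to universal forms in \cite{Ka} and \cite{KY}. No assumption on units or on the class number is needed here.

\begin{proposition}\label{Prop:Large}
If $d\geq2$ and $\Delta>d^dX_1^{4d}$, then $m(K)\geq2^d$.
\end{proposition}

\begin{proof}
By Lemma~\ref{Lemma:Primes}(2), there are at least $2^d$ rational primes $p\leq X_1$, unramified in $K$, for which some totally positive $\pi_p\in\OK$ has norm $p$. In a totally positive definite universal lattice, choose $v_p$ with $Q(v_p)=\pi_p$. It suffices to show that these vectors are pairwise orthogonal.

Suppose that $b=B(v_p,v_q)\neq0$ for some $p\neq q$. Put $\eta=\pi_p\pi_q/b^2$ and $F=\Q(\eta)$. The only primes of $K$ at which $\eta$ has odd valuation are $(\pi_p)$ and $(\pi_q)$. Let $\p$ be the prime of $F$ below $(\pi_p)$. As $p$ is unramified, $\eta$ has the same valuation at all primes of $K$ above $\p$. So $(\pi_p)$ is the only prime above $\p$. Its ramification index and residue degree are $1$, and therefore $F=K$.

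It follows that the algebraic integers
\[
\gamma_j=b^{2d-2}\eta^j=(\pi_p\pi_q)^jb^{2(d-1-j)},\qquad0\leq j\leq d-1,
\]
are linearly independent over $\Q$. The Cauchy--Schwarz inequality gives $\sigma_i(b)^2\leq\sigma_i(\pi_p\pi_q)$, so $|\sigma_i(\gamma_j)|\leq\sigma_i(\pi_p\pi_q)^{d-1}$. By Hadamard's inequality,
\[
\Delta\leq\det\bigl(\sigma_i(\gamma_j)\bigr)^2\leq d^d(pq)^{2d-2}\leq d^dX_1^{4d},
\]
contrary to the assumption.
\end{proof}

Since $m^*(K)\geq m(K)$, this completes the proof of Theorem~\ref{Thm:General}, and hence of Theorem~\ref{Thm:Main}. Corollary~\ref{Cor:Order} follows from Theorem~\ref{Thm:General}, inequality \eqref{Eq:ClassNumber} and Proposition~\ref{Prop:Upper}.

\section*{Open questions}

It is natural to ask whether there is an absolute $c>1$ such that every universal form over every totally real field of large degree $d$ has at least $c^d$ variables. We have not proved this, and three separate obstacles remain.

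First, we have no control over the signature of $B(v,w)$. This is why the descent bounds $m^*(K)$ rather than $m(K)$ when some signatures of units are missing. Since $m(K)\geq|\UK^+/\UK^2|$, only fields with $1<|\UK^+/\UK^2|\leq e^{o(d)}$ are at issue.

Second, Theorem~\ref{Thm:Cover} extends to non-classical lattices by scaling, but the descent does not. There only $2B(v,w)$ is integral, and it need not be smaller than $Q(v)$ and $Q(w)$.

Third, the constants in Theorem~\ref{Thm:Cover} grow very quickly with $x$, and we use the bound on the class number to keep $x_0$ bounded. Can $D$ and $n$ be taken polynomial in $x$, as they can over $\Z$?

\appendix

\section{An upper bound in every signature}\label{App}

For the totally positive signature, the following construction is due to Kala and Yatsyna \cite{KY}. We adapt it to an arbitrary signature and keep track of the degree.

\begin{proposition}\label{Prop:Upper}
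For every totally real field $K$ and every signature $s$, we have $m_s(K)\leq10^{6d}\Delta^4$.
\end{proposition}

\begin{proof}
\emph{An element of signature $s$.} Put $\rho=\Delta^{1/d}$ and $H=100\rho$, and define $f(y)=\prod_i\max\{0,1-|y_i|/H\}$ on $\R^d$. Its Fourier transform satisfies $\hat f(0)=H^d$ and $|\hat f(\xi)|\leq H^dg(\xi)$, where $g(\xi)=\prod_i\min\{1,|H\xi_i|^{-2}\}$.

Embed $K$ in $\R^d$, and let $\delta$ run over the codifferent. If $\delta\neq0$, then $|\Nm(\delta)|\geq1/\Delta$, so $g(\delta)\leq100^{-2d}$. For the same reason, each half-open unit cube contains at most one of the points $\rho\delta$. This gives $\sum_\delta g(\delta)^{3/4}\leq(2+2\zeta(3/2))^d\leq8^d$, and hence
\[
\sum_{\delta\neq0}g(\delta)\leq10^{-d}8^d<1.
\]
By Poisson summation, $\sum_{\alpha\in\OK}f(\alpha-Hs)>0$. So there is $a\in\OK$ with $0<s_i\sigma_i(a)<2H$ for all $i$. It has signature $s$, and $|\Nm(a)|\leq200^d\Delta$.

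\emph{Removing squares.} Let $\alpha\in\OK$ have signature $s$ and $|\Nm(\alpha)|>|\Nm(a)|\Delta$. Minkowski's theorem gives a nonzero $\beta\in\OK$ with $\sigma_i(\beta)^2<\sigma_i(\alpha/a)$ for all $i$. Then $\alpha-a\beta^2$ has signature $s$ and smaller absolute norm. By induction, every integer of signature $s$ has the form $\alpha_0+a\gamma$, where $\gamma$ is a sum of squares in $\OK$, and $\alpha_0$ has signature $s$ and $|\Nm(\alpha_0)|\leq200^d\Delta^2$. These $\alpha_0$ fall into at most $4^d(200^d\Delta^2)^2$ classes modulo $\UK^2$.

\emph{The number of squares.} Write $\gamma$ as a sum of as many nonzero squares as possible; their number is bounded by $\nu(\gamma)$. If two terms $\beta_1^2\neq\beta_2^2$ had $\beta_1\equiv\beta_2\pmod2$, then
\[
\beta_1^2+\beta_2^2=2\Bigl(\frac{\beta_1+\beta_2}2\Bigr)^2+2\Bigl(\frac{\beta_1-\beta_2}2\Bigr)^2
\]
would give a longer sum. So at most $2^d$ different squares occur. Applying Lagrange's theorem to their multiplicities, we see that $\gamma$ is a sum of $2^{d+2}$ squares.

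Thus the diagonal form with one coefficient $\alpha_0$ from each class and with $2^{d+2}$ coefficients equal to $a$ is universal of signature $s$. Its rank is at most $160000^d\Delta^4+2^{d+2}\leq10^{6d}\Delta^4$.
\end{proof}

\end{document}
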